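\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\RT}{\RR_{\mathcal{T}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sC}{{}^*\CC}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\title[Definability of Riemann maps and harmonic functions]{Definability of Riemann maps and harmonic functions in an o-minimal structure}
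\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an o-minimal expansion of $\RR_{\an,\exp}$ that defines the Riemann map of every bounded, simply connected, semianalytic plane domain, as well as the solution of every planar Dirichlet problem with bounded semianalytic data. Kaiser obtained such results when the angles at singular boundary points are irrational multiples of $\pi$. We allow all angles, including cusps. We also show that $\RR_{\G,\exp}$ does not suffice, and that at a cusp the domain of definability cannot be enlarged to a sector.
\end{abstract}

\maketitle

\section{Introduction}

A function definable in an o-minimal structure does not oscillate, and neither does anything obtained from it by differentiation, composition, inversion or passage to a limit. Its level sets, for instance, have a uniformly bounded number of connected components. It is therefore worth knowing which constructions of analysis lead from tame data to definable functions. The basic supply of tame data is the structure $\RR_{\an}$, whose bounded definable subsets of the plane are the bounded semianalytic sets.

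Two of the oldest such constructions are conformal mapping and the solution of the Dirichlet problem. Along a regular analytic boundary arc, both are controlled by Schwarz reflection, so the question concerns the singular boundary points. At a corner of angle $\alpha>0$, the solutions have asymptotic expansions in the monomials $z^{m+n\pi/\alpha}$, with logarithmic terms if $\alpha/\pi$ is rational (Lehman \cite{Leh}, Wasow \cite{Was}). At a cusp, where $\alpha=0$, the Riemann map approaches its boundary value exponentially fast (see Kaiser and Lehner \cite{KL}). Asymptotic information of this kind does not exclude oscillation in flat terms.

Kaiser proved o-minimality under the hypothesis that the angles at singular boundary points are irrational multiples of $\pi$. The Riemann map is then definable in the structure $\RR_{\Q}$ of Kaiser, Rolin and Speissegger \cite{KRS}, see \cite{K1}, and the Dirichlet solution for continuous semianalytic boundary values is definable in $\RR_{\Q,\exp}$, see \cite{K2}. Apart from special domains such as polygons, the cases of rational angles and of cusps have, to our knowledge, remained open.

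We remove the hypothesis on the angles. By a \textbf{circle domain} we mean a bounded domain whose boundary is a finite union of disjoint circles. The \textbf{Dirichlet solution} for a bounded, piecewise continuous boundary function $b$ is the bounded harmonic function that tends to $b$ at every point of continuity of $b$.

\begin{theorem}\label{main}
There is an o-minimal expansion $\RT$ of $\RR_{\an,\exp}$ that defines, for every bounded semianalytic domain $\Omega\subseteq\CC$ without isolated boundary points,
\begin{enumerate}
\item every biholomorphic map from $\Omega$ onto a circle domain, and in particular the Riemann map if $\Omega$ is simply connected;
\item the Dirichlet solution for every bounded semianalytic function $b:\partial\Omega\to\RR$;
\item the Green function of $\Omega$, as a function of both of its arguments.
\end{enumerate}
\end{theorem}

Our starting point is the method by which Padgett and Speissegger \cite{PS} define holomorphic continuations of multisummable functions in the structure $\RR_{\G}$ of Van den Dries and Speissegger \cite{DS}. They substitute $ze^{iw}$ for $z$, so that the angle becomes a convergent variable, and they recover real and imaginary parts from the function and its mirror image. They also find where definability in $\RR_{\G,\exp}$ stops: at a singular direction of summation, where two Borel sums differ by an exponentially small term.

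A cusp points in just such a direction, and such directions also occur at rational corners. We therefore treat a function and its mirror image as two separate complex-valued functions, and we express \emph{both} through exponentials and through sums taken on one and the same side of each singular direction. These one-sided sums form a quasianalytic class. The substitution of \cite{PS} then makes Weierstrass division available for them, which suffices to verify an o-minimality criterion of Lion \cite{Lion}.

Several other ideas are borrowed. The quasianalyticity proof combines Ilyashenko's Phragm\'en--Lindel\"of principle for cochains \cite{Il} with the relative Watson lemma of Malgrange and Ramis \cite{MR}, written in terms of Dyn'kin's pseudoanalytic extensions \cite{Dy}. Exponentials are handled by the valuation-theoretic argument of Wilkie \cite{W}. Continuation to a quadratic domain by repeated reflection is due to Kaiser \cite{K1,K2}. Expansions on nested complex domains, followed by a counting argument, are also the announced method of the recent preprint \cite{OAI} on limit cycles; we use nothing from it.

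Section \ref{setup} defines $\RT$ and reduces its o-minimality to a statement about systems of equations, which is proved in Sections \ref{qa_sec} and \ref{scale_sec}. Section \ref{parabolic_sec} supplies the one-sided sums that we need. In Section \ref{wedge_sec} we analyze corners and cusps and prove Theorem \ref{main}, and in Section \ref{optimal_sec} we discuss its optimality.

\section{Implicit holomorphic continuations}\label{setup}

We write $\zeta=\xi+i\theta$ for a complex variable and $\LL$ for the Riemann surface of the logarithm. For $C>0$, we consider the \textbf{quadratic domain}
\[
Q_C:=\{\zeta\in\CC:\ \xi>C|\zeta|^{1/2}\},
\]
on which $\xi>C^2$ and $|\theta|<\xi^2/C^2$. A set $S\subseteq\RR$ is \textbf{natural} if $S\cap(-\infty,N)$ is finite for all $N$. A bounded open interval is \textbf{wide} if it contains $0$ and has length greater than $\pi$.

\begin{defn}\label{Qdef}
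Let $I$ be a wide interval and $B$ a complex Banach space. We denote by $\Q_I(B)$ the set of germs at $+\infty$ of $B$-valued functions that have a $C^1$ extension $F$ to some $Q_C$ with the following properties, as $\xi\to\infty$ in $Q_C$.
\begin{enumerate}
\item There are $b_\beta\in B$, with $\beta$ ranging over a natural set, such that for every $N$,
\[F(\zeta)=\sum_{\beta<N}b_\beta e^{-\beta\zeta}+O(e^{-N\xi}).\]
\item There are $c>0$ and a finite set $K\subseteq(0,\infty)$ such that
\[\|\dbar F(\zeta)\|=O\Big(\sum_{\kappa\in K,\ \kappa\theta\notin I}\exp(-ce^{\kappa\xi})\Big).\]
\end{enumerate}
\end{defn}

The last sum is empty for small $|\theta|$, so $F$ is holomorphic on a half-strip around the real axis. Our choice of side is expressed by the wide intervals
\[I_\delta:=\left(-\tfrac\pi2+\delta,\ \tfrac\pi2+2\delta\right),\qquad\delta>0\text{ small}.\]

\begin{defn}
Let $\psi$ be holomorphic on a sector at $0$ around the direction $\theta_0$. We call $\psi$ \textbf{lateral} in this direction if the germ $\xi\mapsto\psi(e^{i\theta_0-\xi})$ and each of its derivatives belong to $\Q_{I_\delta}(\CC)$ for all sufficiently small $\delta>0$. In this case $\psi'$ is lateral as well.
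\end{defn}

We fix a nonprincipal ultrafilter on $\NN$ and let $\sC$ be the corresponding ultrapower of $\CC$. A point $a\in\sC^n$ is represented by a sequence $(a_\nu)$, and a statement about $a$ is meant to hold for almost all $\nu$. Thus $a$ is \textbf{standard} if $a_\nu$ is almost always equal to one fixed point, and $a\in{}^*U$ if $a_\nu$ is almost always in $U$. A bounded $a$ has a limit $\lim a\in\CC^n$.

\begin{defn}\label{elem}
An equation in $y_1,\dots,y_M$ is \textbf{elementary at} $a\in\sC^M$ if it is satisfied by $a$ and has one of the following forms:
\begin{enumerate}
\item[(E1)] $P(y)=0$, where $P$ is a polynomial over $\CC$;
\item[(E2)] $y_k=h(y_{j_1},\dots,y_{j_s})$, where $(a_{j_1},\dots,a_{j_s})$ is bounded and $h$ is holomorphic near its limit;
\item[(E3)] $y_k=\psi(y_j)$, where $a_j\ne0$, $\lim a_j=0$, and $\psi$ is lateral in the direction of $\lim a_j/|a_j|$;
\item[(E4)] $y_k=\exp(y_j)$, where $\Im a_j$ is bounded.
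\end{enumerate}
A function $f$ that is holomorphic near $a\in\sC^n$ is \textbf{implicit at} $a$ if there are $a'\in\sC^N$ and $N$ equations, elementary at $(a,a')$, with the following properties: their Jacobian matrix with respect to the last $N$ variables is invertible at $(a,a')$, and $f$ agrees near $a$ with a component of the resulting implicit function.

A real analytic function on an open set $U\subseteq\RR^n$ is \textbf{tame} if its local holomorphic continuation is implicit at every point of ${}^*U$. We let $\RT$ be the expansion of the real field by all tame functions $\RR^n\to\RR$, for $n\in\NN$.
\end{defn}

\begin{rmk}\label{closure}
(1) Implicit functions are closed under sums, products, composition and division by nonvanishing functions, because joining the systems gives a block triangular Jacobian matrix. They are closed under local inversion at noncritical points, by exchanging two variables. Since the partial derivatives of the functions in (E1)--(E4) are of the same kinds, Cramer's rule shows that they are closed under differentiation. In particular, $\log w$ and the real powers of $w$ are implicit at every $a\neq0$, provided the branch is chosen with $\arg a$ bounded.

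(2) Let $f$ be holomorphic on an open set $U\subseteq\CC$, and let $f^*(w):=\overline{f(\bar w)}$ be its mirror image. Suppose that $f$ is implicit at $a$ and $f^*$ is implicit at $\bar a$, for all $a\in{}^*U$. Then $\Re f$ is tame, because $2\Re f(x+iy)=f(x+iy)+f^*(x-iy)$, and similarly so is $\Im f$.
\end{rmk}

\begin{theorem}\label{omin}
The structure $\RT$ is o-minimal and expands $\RR_{\an,\exp}$. It defines every tame function on a bounded open box.
\end{theorem}

We deduce this from the next two statements. The proof of the first occupies Sections \ref{qa_sec} and \ref{scale_sec}.

\begin{prop}\label{standard}
If $M$ equations are elementary at $a\in\sC^M$ and have an invertible Jacobian matrix at $a$, then $a$ is standard.
\end{prop}

\begin{fact}[Lion \cite{Lion}]\label{lion}
For each $n$, let $\mathcal F_n$ be an $\RR$-algebra of real analytic functions on $\RR^n$ containing the affine functions. Suppose that this family is closed under partial derivatives, right composition with affine maps, and reciprocals of nowhere vanishing functions. Suppose also that for all $n$, $g\in(\mathcal F_n)^n$ and $t\in\RR^n$, the equation $g(x)=t$ has only finitely many nonsingular solutions. Then the expansion of the real field by all these functions is o-minimal.
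\end{fact}

\begin{proof}[Proof of Theorem \ref{omin}]
The tame functions on the spaces $\RR^n$ have the closure properties of Fact \ref{lion}, by Remark \ref{closure}(1). Suppose that a tame system $g(x)=t$ has pairwise distinct nonsingular solutions $a_\nu$. Join the systems that define the components of $g$ at $a$, and add the $n$ equations setting these components equal to those of $t$. The result is a square elementary system with a nonsingular solution that is not standard, contrary to Proposition \ref{standard}. So $\RT$ is o-minimal.

The real exponential function is tame, hence so is the bijection $e^x/(1+e^x)$ from $\RR$ onto $(0,1)$. Composing with it shows that tame functions on bounded open boxes are definable. By (E2), these include the functions that are analytic near the closed box.
\end{proof}

\section{Quasianalyticity}\label{qa_sec}

\begin{prop}\label{qa}
A germ in $\Q_I(B)$ whose coefficients $b_\beta$ all vanish is zero.
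\end{prop}

\begin{proof}
Applying linear functionals, we may assume that $B=\CC$. Increasing $C$, we may assume that $F$ is $C^1$ near the closure of $Q_C$ and that the estimates of Definition \ref{Qdef} hold on that closure. Write $K=\{\kappa_1<\dots<\kappa_m\}$, where we may take $m\ge1$.

Let $D$ be $Q_C$ or a half-strip in $Q_C$, and let $\omega$ be holomorphic near $\overline D$. If $N\ge1$ and $e^{N\omega}F$ is bounded on $D$, then
\begin{equation}\label{max}
\sup_D|e^{N\omega}F|\le\sup_{\partial D}|e^{N\omega}F|+C_0\sup_D e^{\xi}|e^{N\omega}\dbar F|,
\end{equation}
where $C_0$ depends only on $C$. Indeed, $e^{-\xi}$ is bounded and integrable on $Q_C$. So the Cauchy transform $v$ of $e^{N\omega}\dbar F$ over $D$ is continuous and bounded by a constant times the last supremum, when that is finite. The function $e^{N\omega}F-v$ is bounded and holomorphic on $D$, and the maximum principle gives \eqref{max}.

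Fix a large $C_1$ and put $S_j:=\{\xi>C_1,\ \kappa_j\theta\in I\}$, so that $S_1\supseteq\dots\supseteq S_m$. We show by induction on $j$ that
\begin{equation}\label{decay}
F=O\big(\exp(-e^{\mu\xi})\big)\text{ on }S_j,\quad\text{for every }\mu\in(0,\kappa_j).
\end{equation}
For $j=1$, take $D=Q_C$ and $\omega=\zeta-2C\sqrt\zeta$. Then $\Re\omega\le\xi$ on $D$, so $e^{N\omega}F$ is bounded, and $\Re\omega\le0$ on $\partial D$. The maximum over $\xi\ge0$ of $(N+1)\xi-ce^{\kappa_1\xi}$ is at most $\kappa_1^{-1}N\log N+O(N)$. Hence \eqref{max} gives
\[\log|F|\le N\big(\kappa_1^{-1}\log N+O(1)-\Re\omega\big).\]
On $S_1$ we have $\Re\omega=\xi-O(\sqrt\xi)$, and the choice $N=e^{\mu\xi}$ yields \eqref{decay}.

Now assume \eqref{decay} for $j$. Let $D\subseteq S_j$ be a slightly narrower half-strip, with axis $\theta=\theta_0$ and width $\pi/\mu$. As $I$ is wide, we can arrange that $\mu<\kappa_j$. Put $\omega=e^{\mu(\zeta-i\theta_0)}$. Then $e^{N\omega}F$ is bounded on $D$ for every $N$, by \eqref{decay}, and $\Re\omega$ is bounded on $\partial D$ by some $R$.

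If $j<m$, then $\dbar F=O(\exp(-c|\omega|^p))$ on $D$, where $p=\kappa_{j+1}/\mu>1$. So the right-hand side of \eqref{max} is at most $\exp(C_2N^{p/(p-1)})$. If $D$ was chosen close enough to $S_j$, then $\Re\omega\ge c_1|\omega|$ on $S_{j+1}$, with $c_1>0$. Taking $N=\eps|\omega|^{p-1}$ for a small fixed $\eps>0$ gives $F=O(\exp(-c_2e^{\kappa_{j+1}\xi}))$ on $S_{j+1}$, which completes the induction.

If $j=m$, then $\dbar F=0$ on $D$, so $|F|\le C_2e^{N(R-\Re\omega)}$ for all $N$. Hence $F(\xi)=0$ for large real $\xi$.
\end{proof}

\section{Expansions in several scales}\label{scale_sec}

We fix a wide interval $I$ and a number $\eta>0$. In this section $\zeta=(\zeta_1,\zeta')=(\zeta_1,\dots,\zeta_r)$ and $\xi_i=\Re\zeta_i$. For $C\ge1$, we consider the convex \textbf{tube}
\[
T_r(C):=\{\zeta\in\CC^r:\ \xi_1>C\xi_2,\ \dots,\ \xi_{r-1}>C\xi_r,\ \xi_r>C,\ |\Im\zeta_i|<\eta\text{ for all }i\}.
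\]
Two functions are identified if they agree on some tube, and an $O$-estimate is required to hold on some tube. We write $G\to g$ if the supremum of $\|G-g\|$ over $T_r(C)$ tends to $0$ as $C\to\infty$. For a compact set $X\subseteq\CC^l$, we let $\mathcal C(X)$ be the Banach algebra of continuous functions on $X$.

\begin{defn}\label{Edef}
Put $\E_0(X):=\mathcal C(X)$. For $r\ge1$, a holomorphic map $G:T_r(C)\to\mathcal C(X)$ belongs to $\E_r(X)$ if, after increasing $C$, there are holomorphic maps $G_\beta:T_{r-1}(C)\to\mathcal C(X)$ belonging to $\E_{r-1}(X)$, with $\beta$ ranging over a natural set, such that:
\begin{enumerate}
\item for every $N$, we have $G(\zeta)=\sum_{\beta<N}G_\beta(\zeta')e^{-\beta\zeta_1}+O(e^{-(N-1)\xi_1})$;
\item for every real $\xi'\in T_{r-1}(C)$, the germ $G(\cdot,\xi')$ belongs to $\Q_I(\mathcal C(X))$ and has coefficients $G_\beta(\xi')$.
\end{enumerate}
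\end{defn}

\begin{lemma}\label{Elemma}
\begin{enumerate}
\item $\E_r(X)$ is an algebra containing $\mathcal C(X)$ and the monomials $e^{\gamma\cdot\zeta}$, for $\gamma\in\RR^r$. Every bounded linear map $\mathcal C(X)\to\mathcal C(X')$ sends $\E_r(X)$ into $\E_r(X')$. If $r\ge1$, then $\E_{r-1}(X)\subseteq\E_r(X)$, and each element of $\E_r(X)$ is $O(e^{A\xi_1})$ for some $A$.
\item If $G\in\E_r(X)^s$, $G\to g$, and $h$ is holomorphic near $g(X)\subseteq\CC^s$, then $h(G)\in\E_r(X)$.
\item If $G\in\E_r(X)$ is nonzero, then $e^{\gamma\cdot\zeta}G\to g$ for some $\gamma\in\RR^r$ and some nonzero $g\in\mathcal C(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. By the inductive hypothesis and the shape of the tubes, each element of $\E_{r-1}(X)$ is $O(e^{\delta\xi_1})$ for every $\delta>0$. Part (1) follows by adding and multiplying expansions. In Definition \ref{Qdef}(2), the factors $O(e^{A\xi})$ coming from the product rule are absorbed by decreasing $c$.

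For (2), fix $\zeta'$ and let $\xi_1\to\infty$. This shows that $G_\beta=0$ for $\beta<0$ and that $G_0\to g$. So $G-G_0=O(e^{-\delta\xi_1})$ for some $\delta>0$. Taylor's formula for $h$ at $G_0$ now gives the expansion of $h(G)$. Its coefficients are polynomials in the $G_\beta$ and in the derivatives of $h$ evaluated at $G_0$. They are holomorphic on one common tube, and they belong to $\E_{r-1}(X)$ by induction. For fixed real $\xi'$ in that tube, the extension $F$ of $G(\cdot,\xi')$ tends to $G_0(\xi')$ in its quadratic domain. So $h(F)$ is defined on a smaller quadratic domain, where it satisfies Definition \ref{Qdef} by Taylor's formula and the chain rule.

For (3), suppose first that all $G_\beta$ vanish. By Proposition \ref{qa}, for each real $\xi'\in T_{r-1}(C)$ the function $G(\cdot,\xi')$ vanishes for large $\xi_1$, hence identically. So $G$ vanishes at all real points of a tube, and $G=0$. Otherwise, let $\beta$ be least with $G_\beta\ne0$. By induction, $e^{\gamma'\cdot\zeta'}G_\beta\to g\ne0$ for some $\gamma'$. The rest of $G$ is $O(e^{-(\beta+\delta)\xi_1})$ for some $\delta>0$, so we can take $\gamma=(\beta,\gamma')$.
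\end{proof}

Let $\A_l$ be the ring of functions $G(\zeta,\eps)$ that belong to $\E_r(X)$ for some closed polydisk $X\subseteq\CC^l$ centered at $0$ and are holomorphic for $\eps$ in its interior. We identify such a function with its restrictions to smaller polydisks. Call $b=(\zeta,\eps)\in\sC^{r+l}$ \textbf{remote} if $\zeta$ lies in every tube and $\lim\eps=0$. Evaluation at a remote point is a ring homomorphism $\A_l\to\sC$.

\begin{lemma}\label{tangent}
Let $b$ be remote, and put
\[V_b:=\{v\in\sC^{r+l}:\ d_bG(v)=0\text{ for all }G\in\A_l\text{ with }G(b)=0\}.\]
Then the projection of $V_b$ on the first $r$ coordinates is surjective.
\end{lemma}

\begin{proof}
We use induction on $l$. There is nothing to prove unless some nonzero $G\in\A_l$ vanishes at $b$. By Lemma \ref{Elemma}(3), we may then assume that $G\to g\ne0$. The function $g$ is holomorphic, and $g(0)=0$ because $G(b)=0$; in particular $l\ge1$. Write $\eps=(\eps',\eps_l)$. After a linear change of these variables, $g(0,\eps_l)$ has a zero of finite order $d$ at $0$.

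Take a small circle $\Gamma$ around $0$, and then a much smaller closed polydisk $X'\subseteq\CC^{l-1}$. On some tube and for $\eps'\in X'$, the function $G(\zeta,\eps',\cdot)$ has exactly $d$ zeros inside $\Gamma$, and they stay away from $\Gamma$. Let $P$ be the monic polynomial with these zeros. Their power sums are
\[\frac1{2\pi i}\int_\Gamma s^j\,\frac{\partial_sG(\zeta,\eps',s)}{G(\zeta,\eps',s)}\,ds.\]
The integrand belongs to $\E_r(X'\times\Gamma)$: the derivative is given by a Cauchy integral, which is a bounded linear map, and $1/G$ is covered by Lemma \ref{Elemma}(2). Integration over $\Gamma$ is also bounded and linear. Hence $P\in\A_{l-1}[\eps_l]$, and $P(b)=0$.

Given $H\in\A_l$, shrink $\Gamma$ and $X'$ to fit its domain; this does not change $P$. Then $H=QP+R$, where $Q$ is holomorphic and
\[R(\eps_l)=\frac1{2\pi i}\int_\Gamma\frac{H(s)}{P(s)}\cdot\frac{P(s)-P(\eps_l)}{s-\eps_l}\,ds.\]
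Here the variables $\zeta$ and $\eps'$ are suppressed. As before, $R\in\A_{l-1}[\eps_l]$.

Write $b=(b',b_l)$. By induction, there is $v'\in V_{b'}$ with any prescribed first $r$ coordinates. The rule $A(b')\mapsto d_{b'}A(v')$ is a well-defined derivation from the image of $\A_{l-1}$ in $\sC$ to $\sC$. Since $b_l$ is algebraic over this image, the derivation extends to the field generated by the image and $b_l$. Let $v_l$ be its value at $b_l$, and put $v=(v',v_l)$. Then $v$ annihilates the differential of every element of $\A_{l-1}[\eps_l]$ that vanishes at $b$. If $H(b)=0$, then both $P$ and $R$ are such elements, so $d_bH(v)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{standard}]
Suppose that $a$ is not standard. Adjoining a new variable together with a linear equation that defines it preserves the hypotheses. We use this twice. First, we adjoin $a_j-\lim a_j$ for every bounded coordinate $a_j$. Then some nonzero coordinate has unbounded $\log|a_j|$. Second, let $y_{k_i}=\exp(y_{j_i})$ be the equations of type (E4), and let $Z\subseteq\sC$ be the $\CC$-span of the $a_{j_i}$. Modulo bounded elements, $\log|z|$ takes only finitely many values for $z\in Z\setminus\{0\}$, because elements with distinct values are linearly independent. We adjoin an element of $Z$ for each value.

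Consider the real span of the numbers $\log|a_j|$ with $a_j\neq0$, modulo bounded elements. This is an ordered real vector space of finite dimension $r\ge1$. So it has a basis represented by positive unbounded $\xi_1,\dots,\xi_r$ with $\lim\xi_{i+1}/\xi_i=0$. For $a_j\ne0$ we can write
\[a_j=d_j\exp(-\gamma_j\cdot\xi+\eps_j),\qquad d_j\in\CC^\times,\quad\gamma_j\in\RR^r,\quad\lim\eps_j=0.\]
Define a map $Y:\CC^{r+M}\to\CC^M$ by
\[
Y_j(\zeta,\eps):=d_j\exp(-\gamma_j\cdot\zeta+\eps_j)\ \text{ if }a_j\ne0,\qquad Y_j(\zeta,\eps):=\eps_j\ \text{ if }a_j=0.
\]
Choose a set $J$ of $r$ indices such that the $\gamma_j$ with $j\in J$ form a basis of $\RR^r$. After adding to $\xi$ a complex vector with limit $0$, we obtain a remote point $b$ with $Y(b)=a$ at which $\eps_j=0$ for all $j\in J$.

We claim that, for suitable $I$ and $\eta$, the equations of types (E1)--(E3) pull back under $Y$ to elements of $\A_M$. For (E1), this follows from Lemma \ref{Elemma}(1). If $a_j$ is bounded and nonzero, then $\gamma_j=0$ or the first nonzero entry of $\gamma_j$ is positive. So $Y_j$ has a limit in $\mathcal C(X)$, and Lemma \ref{Elemma}(2) covers (E2).

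For (E3), choose one $\delta$ that works for all the lateral functions in the system, and let $I$ be a wide interval whose closure lies in $I_\delta$. We have
\[\psi(Y_j)=F(\gamma_j\cdot\zeta-\eps_j-\log|d_j|)\quad\text{for some }F\in\Q_{I_\delta}(\CC).\]
Omitting the initial variables on which this does not depend, we may assume that the first entry $\gamma_{j1}$ of $\gamma_j$ is positive. If $\eta$ and $X$ are small, the argument of $F$ stays in a half-strip where $F$ is holomorphic, and the expansion of $F$ gives Definition \ref{Edef}(1). For real $\zeta'$, the same formula provides the extension required in Definition \ref{Edef}(2), with $\gamma_{j1}K$ in place of $K$. Indeed, for small $X$ and all $\kappa\in K$, the condition $\kappa\gamma_{j1}\Im\zeta_1\in I$ implies that $\kappa\Im(\gamma_{j1}\zeta_1-\eps_j)\in I_\delta$. This proves the claim.

Since $\Im a_{j_i}$ is bounded, the $i$th equation of type (E4) is equivalent near $b$ to
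\[L_i:=\gamma_{k_i}\cdot\zeta+\big(Y_{j_i}-\eps_{k_i}-\log d_{k_i}\big)=0,\]
for a fixed complex value of $\log d_{k_i}$. The term in parentheses belongs to $\A_M$.

The vectors $\gamma_{k_i}$ do not span $\RR^r$. Otherwise, a linear combination of the equations $L_i(b)=0$ would give $z\in Z$ with $z-\xi_r$ bounded. By our second adjunction, $\log\xi_r$ would then lie in the real span of $\xi_1,\dots,\xi_r$ modulo bounded elements. This is impossible, as $\log\xi_r$ is unbounded and $\lim(\log\xi_r)/\xi_r=0$.

Whenever $\sum_i\lambda_i\gamma_{k_i}=0$ with real $\lambda_i$, the function $\sum_i\lambda_iL_i$ belongs to $\A_M$ and vanishes at $b$. So the restrictions of the forms $d_bL_i$ to $V_b$ span a space of dimension less than $r$. By Lemma \ref{tangent}, they have a common zero $v\in V_b\setminus\{0\}$. The vector $d_bY(v)$ lies in the kernel of the Jacobian matrix of our system. Moreover, $d\eps_j(v)=0$ for $j\in J$, and $d_bY$ is injective on the subspace defined by these conditions. So $d_bY(v)\ne0$, a contradiction.
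\end{proof}

\section{Parabolic germs}\label{parabolic_sec}

Let $g(w)=w+aw^{k+1}+\cdots$ be a holomorphic germ, with $a\ne0$ and $k\ge1$. Let $\theta_j=\theta_0+j\pi/k$, for $j\in\ZZ$, be the directions in which $aw^k$ is real, and put
\[V_j:=\{w\in\LL:\ |\arg w-\theta_j|<\pi/k\}.\]
Statements about functions on $V_j$ refer to small $|w|$ in each closed subsector. Parts (1) and (2) of the next lemma belong to the classical theory of \'Ecalle and Voronin; see Ilyashenko and Yakovenko \cite[Section 21]{IY}.

\begin{lemma}\label{parabolic}
Let $h$ be holomorphic near $0$.
\begin{enumerate}
\item The equation $H\circ g-H=h$ has a formal solution $\hat H=c\log w+\sum_{n\ge-k}c_nw^n$, unique up to an additive constant. On each $V_j$, it has a holomorphic solution $H_j$ asymptotic to $\hat H$.
\item A $g$-invariant holomorphic function on $V_j$ with at most polynomial growth in $1/|w|$ is constant.
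\item If $k(\theta-\theta_j)\in(-\frac\pi2,\frac\pi2]$, then $H_j-c\log w$ is lateral in the direction $\theta$. Hence $H_j$ is implicit at every point with limit $0$ and limiting argument $\theta$.
\end{enumerate}
\end{lemma}

For $h=1$ we write $\Phi_j$ in place of $H_j$. This is a \textbf{Fatou coordinate}, and $\Phi_j\sim-1/(kaw^k)$.

\begin{proof}
(1) The operator $H\mapsto H\circ g-H$ sends $w^n$ to $naw^{n+k}+\cdots$ and $\log w$ to $aw^k+\cdots$, which gives the formal statement. Subtracting a truncation of $\hat H$, we may assume that $h=O(w^N)$ with $N>k$. On $V_j$ we have the standard estimate $|g^{\pm n}(w)|^{-k}\ge c_0(|w|^{-k}+n)$, with the upper sign if $\theta_j$ is an attracting direction and the lower sign otherwise. So $-\sum_{n\ge0}h\circ g^n$, respectively $\sum_{n\ge1}h\circ g^{-n}$, converges to a solution that is $O(w^{N-k})$. The resulting $H_j$ does not depend on $N$, because an invariant function that tends to $0$ along orbits vanishes.

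(2) The function $\Phi_j$ maps a subsector of $V_j$ injectively onto a set containing a right or a left half-plane. In the coordinate $\Phi_j$, the given function is therefore entire, $1$-periodic and of polynomial growth.

(3) On $V_j\cap V_{j+1}$, the difference $H_j-H_{j+1}$ is $g$-invariant and tends to $0$. So it is a holomorphic function, vanishing at $0$, of whichever of $e^{\pm2\pi i\Phi_j}$ is small there. Hence it is $O(\exp(-c_1|w|^{-k}))$.

In the chart $w=e^{i\theta-\zeta}$, the sector $V_j$ is given by $k\Im\zeta\in(s-\pi,s+\pi)$, where $s=k(\theta-\theta_j)$. By hypothesis, this interval contains the closure of $I_\delta$ for small $\delta$. Glue the functions $H_n-c\log w$, for $n\in\ZZ$, by a smooth $2\pi$-periodic partition of unity in $\Im\zeta$ whose $j$th member equals $1$ where $k\Im\zeta\in I_\delta$. The result satisfies Definition \ref{Qdef} with $K=\{k\}$. By Cauchy's estimates, the same construction applies to the derivatives.
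\end{proof}

\section{Corners and cusps}\label{wedge_sec}

A \textbf{wedge} is a set
\[W=W_\rho:=\{x+iy:\ 0<x<\rho,\ 0<y<\lambda(x)\},\]
where $\lambda$ is real analytic near $[0,\rho]$, vanishes at $0$ and is positive on $(0,\rho]$. Its \textbf{angle} is $\alpha:=\arctan\lambda'(0)$. We write $\Gamma_1$ and $\Gamma_2$ for its open lower and upper sides. A holomorphic function $f$ on $W$ has \textbf{analytic data} if $\Re f$ is bounded, extends continuously to $\Gamma_1\cup\Gamma_2$, and is given on each side by a function of $x$ that is analytic near $[0,\rho)$.

\begin{theorem}\label{wedge}
If $f$ has analytic data on $W_\rho$ and $\rho'<\rho$, then the restriction of $f$ to $W_{\rho'}$ is definable in $\RT$.
\end{theorem}

We first explain how this gives the main result.

\begin{proof}[Proof of Theorem \ref{main}]
An analytic function on $\Omega$ is definable in $\RR_{\an}$ on each compact semianalytic subset. By compactness, it therefore suffices for (1) and (2) to work near a point $p\in\partial\Omega$. There, $\Omega$ is a finite union of curvilinear sectors, each lying between two half-branches of $\partial\Omega$, which may coincide. By Puiseux's theorem, each half-branch has a convergent parametrization $p+t^d(c_0+c_1t+\cdots)$ with $c_0\ne0$, and along it $b$ is a convergent series in a root of $t$.

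Substitute $z=p+w^N$, where $N>4$ is sufficiently divisible. The two sides of a given sector become regular analytic arcs meeting at an angle less than $\pi/2$, and $b$ becomes analytic on each of them up to $0$. A local biholomorphic change of $w$ straightens the first side. So the germ of the sector is identified with the germ of a wedge $W$, by a biholomorphic map definable in $\RR_{\an}$.

For (2), the Dirichlet solution is the real part of a holomorphic function on $W$ with analytic data, and Theorem \ref{wedge} applies.

For (1), the given map $\phi$ is proper. So it sends a small $W$ into a small neighborhood of one boundary circle $|z-z_0|=R$. Then $f:=\log((\phi-z_0)/R)$ has analytic data, equal to zero, and is thus definable. It is also bounded near $0$. Indeed, after mapping $W$ conformally onto a half-plane, $\Re f$ is a bounded harmonic function that vanishes on a punctured boundary interval, so $f$ extends across that interval by reflection. Hence $\phi=z_0+Re^f$ is definable.

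For (3), Koebe's theorem and (1) reduce the claim to a circle domain. There, by reflection, the Green function is real analytic near each point of $\overline\Omega\times\overline\Omega$, up to the terms $-\log|z-w|$ and $\log|z-w^*|$, where $w^*$ is the reflection of $w$ in a boundary circle. So it is definable in $\RR_{\an,\exp}$.
\end{proof}

For the rest of this section, $f$ has analytic data on $W$. For $j=1,2$, let $\sigma_j$ be the Schwarz reflection in $\Gamma_j$, and let $h_j$ be the holomorphic germ at $0$ that equals $\Re f$ on $\Gamma_j$. Then $f$ continues across $\Gamma_j$ by
\[f\circ\sigma_j=2h_j\circ\sigma_j-\bar f.\]
In particular, near $0$ it is holomorphic on a neighborhood of the \textbf{double wedge} $D:=(\overline W\cup\sigma_1\overline W)\setminus\{0\}$, and $\Re f$ is bounded on $D$. The holomorphic germ $g:=\sigma_2\circ\sigma_1$ maps the lower side of $D$ to the upper side, and near the lower side we have
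\begin{equation}\label{cohom}
f\circ g-f=h,\qquad\text{where }h:=2(h_2\circ g-h_1).
\end{equation}

\subsection{Cusps}

\begin{lemma}\label{cusp}
If $\alpha=0$, then $f$ is implicit at every point of ${}^*W$ with limit $0$.
\end{lemma}

\begin{proof}
Write $\lambda(x)=\lambda_0x^{k+1}+\cdots$, with $\lambda_0>0$ and $k\ge1$. Then $g(w)=w+2i\lambda_0w^{k+1}+\cdots$. Take $\theta_j=-\pi/(2k)$, so that Lemma \ref{parabolic}(3) applies to the direction $\theta=0$. Let $\Phi$ be the Fatou coordinate and $H$ the solution of $H\circ g-H=h$ on $V_j$. Both are implicit at the given point.

We have $\Phi\sim i/(2k\lambda_0w^k)$, and this relation may be differentiated. So $\Phi$ maps the lower side of $D$ to a curve going to $i\infty$ with asymptotically vertical tangent, and it maps the upper side to the translate of this curve by $1$. Thus $E:=e^{2\pi i\Phi}$ identifies the germ of $D$, with its sides glued by $g$, with a punctured neighborhood of $0$. By \eqref{cohom}, there is a holomorphic function $A$ on a punctured disk such that
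\begin{equation}\label{cuspformula}
f=H+A(e^{2\pi i\Phi}).
\end{equation}
As $\Re f$ is bounded and $H=O(|w|^{-k})$, we have $\Re A(E)=O(\log(1/|E|))$. Computing the Laurent coefficients of $A$ from $\Re A$ shows that $A$ is holomorphic at $0$.

In order to use (E4), it remains to check that $\Re\Phi$ is bounded on $W$. Since $\sigma_1g\sigma_1=g^{-1}$, the function $-\Phi^*$ satisfies the same equation as $\Phi$. By uniqueness of the formal solution, $\Phi+\Phi^*$ has a constant asymptotic expansion. So $\Re\Phi$ is bounded on $\Gamma_1$ near $0$. Finally, $\lambda(x)\Phi'(x+iy)$ is bounded on $W$ near $0$, so $\Phi$ varies by a bounded amount along each vertical segment in $W$.
\end{proof}

\subsection{Corners}
Now let $\alpha>0$. We lift $g$ to $\LL$ so that it adds $2\alpha+o(1)$ to the argument. In the chart $w=e^{-\zeta}$, it has the form $\zeta\mapsto\zeta-2i\alpha+O(e^{-\xi})$. The next lemma is a version of results in \cite{Leh,Was,K2}; we include a proof to obtain the form we need.

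\begin{lemma}\label{expansion}
The function $f(e^{-\zeta})$ continues holomorphically to some $Q_C$, where it satisfies \eqref{cohom}. On each half-strip, $\Re f$ and $df/d\zeta$ are bounded. If $N\ge1$ and $e^{2in\alpha}\ne1$ for all integers $n$ with $0<n<N$, then on $Q_C$ we have
\[f=c\log w+\sum_{m,n\ge0}a_{mn}w^{m+n\pi/\alpha}+O(|w|^{N-1/2}),\]
where the sum is finite and $c=h(0)/(2i\alpha)$.
\end{lemma}

\begin{proof}
For large $C$, a point of $Q_C$ is brought into $D$ by $O(1+|\theta|)=O(\xi^2)$ applications of $g$ or of $g^{-1}$, and these change $\xi$ by a bounded amount. So \eqref{cohom} continues $f$ to $Q_C$ and shows that $\Re f$ is bounded on half-strips. The bound on the derivative follows from the Borel--Carath\'eodory inequality.

By the hypothesis on $N$, there is a polynomial coordinate $v=w+O(w^2)$ with $v\circ g=e^{2i\alpha}v(1+O(v^N))$. For the same reason, there is a polynomial $P$ such that $f_1:=f-P(v)-c\log v$ satisfies $f_1\circ g-f_1=O(v^N)$. By the derivative bound, $f_1(e^{2i\alpha}v)-f_1(v)=O(v^N)$ on each sector of bounded opening.

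In the variable $s=v^{\pi/\alpha}$, the jump of $f_1$ under one full turn is thus $O(|s|^{N\alpha/\pi})$. Let $J$ be the Cauchy integral of this jump along a segment $[0,s_0]$. Then $f_1-J$ is single-valued and of at most logarithmic growth, hence holomorphic at $s=0$. Expanding the Cauchy kernel shows that $J$ is a polynomial in $s$ up to an error $O(|s|^{N\alpha/\pi}\log(1/|s|))$. By rotating the path of integration near $0$, this holds on a sector of opening greater than $2\pi$.

So there is a polynomial $P_1$ such that $f_2:=f_1-P_1(v^{\pi/\alpha})$ is $O(\xi e^{-N\xi})$ on a half-strip of width greater than $2\alpha$. We also have $f_2\circ g-f_2=O(e^{-N\xi})$ on all of $Q_C$. Moving a point into that half-strip in $O(\xi^2)$ steps gives $f_2=O(\xi^2e^{-N\xi})$ on $Q_C$. It remains to expand $v$, $v^{\pi/\alpha}$ and $\log v$ in terms of $w$.
\end{proof}

\begin{lemma}\label{corner}
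If $\alpha>0$, then $f$ is implicit at every point of ${}^*W$ with limit $0$.
\end{lemma}

\begin{proof}
Let $\theta$ be the limiting argument of the point. If $\alpha/\pi$ is irrational, then Lemma \ref{expansion} applies for every $N$. With Cauchy's estimates, it shows that $f-c\log w$ is lateral in every direction, and we are done.

So let $\alpha=\pi p/q$ with positive integers $p$ and $q$, and let $\tau$ be the deck transformation of $\LL$ that adds $2\pi$ to the argument. It commutes with $g$, and $G:=\tau^{-p}\circ g^q$ is the lift of a holomorphic germ tangent to the identity.

Suppose first that $G$ is the identity. Then $g$ is the rotation by $2\alpha$ in some holomorphic coordinate $v$. Write $h=\sum c_nv^n$. A solution of \eqref{cohom} is given by the convergent series
\[\sum_{e^{2in\alpha}\ne1}\frac{c_nv^n}{e^{2in\alpha}-1}+\frac{\log v}{2i\alpha}\sum_{e^{2in\alpha}=1}c_nv^n.\]
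It differs from $f$ by a $g$-invariant function of at most logarithmic growth, that is, by a holomorphic germ in $v^{\pi/\alpha}$. So $f$ is implicit.

Now let $G(w)=w+aw^{k+1}+\cdots$ with $a\ne0$. Let $y$ be a conformal map from $W$ onto the upper half-plane with $y(0)=0$. On a smaller wedge, $-i\log y$ has analytic data, equal to $0$ and $\pi$ on the two sides. By \eqref{cohom} and Lemma \ref{expansion} with $N=1$, the map $y$ continues to a map into $\LL$ with
\begin{equation}\label{yasymp}
y\circ g=\tau\circ y,\qquad\log y=\frac\pi\alpha\log w+\text{const}+O(|w|^{1/2}).
\end{equation}
In particular, $y$ is invertible near $0$ on each sector of bounded opening. The map $\tilde G:=y\circ G\circ y^{-1}$ commutes with $\tau$, because $G$ commutes with $g$. By \eqref{yasymp} and its derivative, $\tilde G$ is therefore the lift of a holomorphic germ
\[\tilde G(y)=y+\tilde ay^{\tilde k+1}+\cdots,\qquad\text{where }\tilde a\,y(w)^{\tilde k}\sim\frac\pi\alpha\,aw^k.\]

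Let $V$ be the sector of $G$ that Lemma \ref{parabolic}(3) associates with $\theta$. By the last relation, $V$ corresponds under $y$ to the sector $\tilde V$ of $\tilde G$ associated with the limiting argument of $y$. Let $\Phi$ and $\tilde\Phi$ be Fatou coordinates on $V$ and $\tilde V$. By Lemma \ref{parabolic}(2),
\[\tilde\Phi\circ y=\Phi+\text{const}.\]
As $\tilde\Phi'\ne0$, it follows that $y$ is implicit at the given point.

The function $f\circ\tau^{-p}-f$ is $g$-invariant, because $h$ is single-valued. Its real part is bounded on sectors of bounded opening. So it equals $\tilde h\circ y$ for a holomorphic germ $\tilde h$ at $0$. Iterating \eqref{cohom}, we get
\[f\circ G-f=\sum_{n=0}^{q-1}h\circ g^n+\tilde h\circ y.\]
Use Lemma \ref{parabolic} to solve $H\circ G-H=\sum_{n<q}h\circ g^n$ on $V$, and $\tilde H\circ\tilde G-\tilde H=\tilde h$ on $\tilde V$. By Lemma \ref{parabolic}(2) again,
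\[f=H+\tilde H\circ y+\text{const},\]
and each term on the right is implicit at the given point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wedge}]
Let $a\in{}^*W_{\rho'}$. If $\lim a\ne0$, then $f$ continues holomorphically to a neighborhood of $\lim a$, so (E2) applies to both $f$ and $f^*$. If $\lim a=0$, then $f$ is implicit at $a$ by Lemmas \ref{cusp} and \ref{corner}. Straightening the lower side of the mirror image of $W$ turns its germ into that of a wedge, on which $f^*$ has analytic data. So the same lemmas show that $f^*$ is implicit at $\bar a$.

By Remark \ref{closure}(2), $\Re f$ and $\Im f$ are tame on $W_{\rho'}$. Their compositions with $(x,s)\mapsto x+is\lambda(x)$ are tame on the box $(0,\rho')\times(0,1)$, hence definable by Theorem \ref{omin}.
\end{proof}

\section{Optimality at a cusp}\label{optimal_sec}

We end with two limitations. The first shows that Theorem \ref{main} fails for $\RR_{\G,\exp}$, even for a cusp between two circles. Let $\varphi$ be the Stirling function, defined by
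\[\log\Gamma(z)=\left(z-\tfrac12\right)\log z-z+\tfrac12\log2\pi+\varphi(z).\]
Padgett and Speissegger show in \cite[Section 5]{PS} that its restriction to $i(1,\infty)$ is not definable in $\RR_{\G,\exp}$.

\begin{prop}
There are a bounded semialgebraic Jordan domain and a continuous semianalytic boundary function whose Dirichlet solution is not definable in $\RR_{\G,\exp}$. Moreover, the restriction of $\varphi$ to $i(1,\infty)$ is definable in $\RT$.
\end{prop}

\begin{proof}
Let $\Sigma:=\{\frac12<\Re z<1,\ \Im z>1\}$, and let $\Omega$ be its image under $z\mapsto1/z$. Put
\[f(z):=\varphi(z)+\tfrac12\log(1-e^{2\pi iz}),\]
and let $u$ be the real part of a primitive of $-if$ near $\overline\Sigma$. As $f(z)=1/(12z)+O(z^{-2})$, the function $u$ has a finite limit at infinity in $\overline\Sigma$. From $|\Gamma(\frac12+it)|^2=\pi/\cosh\pi t$ and $|\Gamma(1+it)|^2=\pi t/\sinh\pi t$, we get
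\begin{align*}
\frac d{dt}u(\tfrac12+it)&=\Re f(\tfrac12+it)=\frac12-t\arctan\frac1{2t},\\
\frac d{dt}u(1+it)&=\Re f(1+it)=1-t\arctan\frac1t-\frac14\log(1+t^{-2}).
\end{align*}
Both right-hand sides are analytic at $t=\infty$ and $O(t^{-2})$. So $u(1/w)$ is the Dirichlet solution on $\Omega$ for a continuous semianalytic boundary function.

Any expansion of $\RR_{\an,\exp}$ that defines $u$ also defines $f=u_y+iu_x$, and hence $\varphi$, on $\overline\Sigma$. Since $\varphi(z)=\varphi(z+1)+(z+\frac12)\log(1+1/z)-1$, it then defines $\varphi$ on $i(1,\infty)$. Both assertions follow.
\end{proof}

The second limitation applies, in particular, to the logarithm of a Riemann map at a cusp.

\begin{prop}
Let $W$ be a wedge of angle $0$, and let $f$ be nonconstant with analytic data equal to zero. Then $f$ is not definable in any polynomially bounded expansion of the real field. It continues holomorphically to a sector around the positive real axis, but on no such sector is the continuation definable in an o-minimal structure.
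\end{prop}

\begin{proof}
Here $h=0$, so \eqref{cuspformula} reads $f=A(e^{2\pi i\Phi})$. This formula gives the continuation. It also shows that $f-A(0)$ is nonzero and flat at $0$ along $\Gamma_1$, which proves the first assertion.

The image under $\Phi$ of a sector around the positive real axis contains arbitrarily long horizontal segments. So the continuation has fibers with arbitrarily many isolated points, contrary to the uniform finiteness property of o-minimal structures.
\end{proof}

\end{document}
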